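\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{question}[subsection]{Question}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Mm}{\mathfrak{M}}
\newcommand{\e}{\epsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avol}{\widehat{\vol}}
\newcommand{\adeg}{\operatorname{\widehat{\deg}}}
\newcommand{\spn}[2]{\langle #1\rangle_{#2}}

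\title{Globally valued fields: stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

A {\em globally valued field} (GVF) is a field with a family of absolute values obeying the product formula, regarded through its heights as a structure of real-valued logic. Ben Yaacov and Hrushovski, who introduced these structures, showed in \cite{BH} that $k(t)^{alg}$ is existentially closed. Szachniewicz \cite{Sz} did the same for $\Qq^{alg}$. Our purpose is to prove that {\em the complete theories of $\Qq^{alg}$ and of $k(t)^{alg}$, with their heights, are stable}. Thus no formula built from polynomial equations and heights, with any number of alternating quantifiers, can order arbitrarily long sequences of points of bounded height. We also describe complete types, definable closure, and forking between models. All three are governed by one inequality, between the height of a vector and the height of the smallest rational subspace containing it.

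A link with stability theory is one of the stated hopes of the subject; see the introduction of \cite{BDHS}, and \cite{CL} for a survey. What was known is the stability of {\em quantifier-free} formulas. This is Theorem 14.2 of the unpublished notes \cite{BH2}, as reported in \cite{Sz}. We have not seen these notes; they also treat free amalgamation, and may overlap with \S\ref{qf-s} and \S\ref{amalg-s}. Quantifier elimination fails, and the definable closure of a tuple can be transcendental over it (Example \ref{ex}). The main problem is therefore to control what the quantifiers add.

Our principal tool is an elementary statement about iterated tensor products of flags. It combines the polynomial growth of commutative algebras with the law of large numbers, in a spirit close to \cite{FW} and to the slope method of \cite{Bo}. Arakelov theory is used only in \S\ref{vol-s}.

Definitions are given in \S\ref{gvf-s}, and the main theorems are stated in \S\ref{classical-s}.

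\S\ref{tree-s} proves the statement on flags. It is used in \S\ref{qf-s} to count quantifier-free types. In \S\ref{comp-s} it is used again, to show that the information carried by quantifiers lies in a countably generated extension.

\S\ref{amalg-s} contains an amalgamation theorem. Sections \ref{tree-s}--\ref{amalg-s} apply to arbitrary GVFs.

\S\ref{vol-s} transfers existential closure from the two classical fields to their ultrapowers. This step is predicted by Conjecture 12.7 of \cite{BDHS}; we need it as a lemma, and include a proof.

Stability is proved in \S\ref{stab-s}, and independence is described in the last section.

\medskip
\noindent{\bf Notation.} If $s,s'$ are tuples, $s\otimes s'$ is the tuple of products $s_is'_j$. If $F\subset M$ are fields and $y\in M^N$, then $\spn{y}{F}$ is the smallest subspace $W$ of $F^N$ with $y\in W\otimes_FM$. If $A$ is a $K$-subspace of a field, $A^n$ is the span of the products of $n$ elements of $A$.

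\section{Globally valued fields}\label{gvf-s}

An absolute value will be either ultrametric (possibly trivial) or induced by an embedding into $\Cc$. For a nonzero tuple $s$ and an absolute value $w$, put $[s](w)=\log\max_i|s_i|_w$.

\begin{defn}
A GVF is a field with a real function $h$ on nonzero finite tuples, vanishing on tuples of length one, such that on each countable subfield $F$ we have
\[ h(s)=\int_\Omega [s](\omega)\,d\nu(\omega) \]
for some measure space $(\Omega,\nu)$ of absolute values of $F$.
\end{defn}

This agrees with the axiomatic definition, by \cite[Theorem 1.2, Corollary 1.3]{BDHS}. We write $\hgt(a)=h(1,a)$. The archimedean absolute values have total mass $\kappa=\hgt(2)/\log 2$. A GVF structure extends to any finite extension \cite[\S3.4]{CM1}. Each local computation below involves countably many elements, and absolute values and integrals will refer to any countable subfield containing them.

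\subsection{The language}
We use unbounded continuous logic \cite{BY}, as in \cite{BDHS}. The metric is discrete. The basic formulas are polynomial equations and heights of tuples of polynomials. The connectives are continuous functions, and the quantifiers are $\sup$ and $\inf$ over sets of bounded height, with a continuous cutoff. An ultrapower $K^U$ consists of the classes of sequences of bounded height, with the limit heights.

A GVF $K$ is {\em existentially closed} if any finite system of equations, inequations and strict height inequalities over $K$ that is solvable in a GVF extension is solvable in $K$. Every GVF extension then embeds over $K$ into an ultrapower of $K$.

\subsection{Divisors}
For a countable field $F$, let $\Div(F)$ be the $\Qq$-span of the functions $[s]$ on the set of all absolute values of $F$. We have $[s]+[s']=[s\otimes s']$ and $\max([s],[s'])=[s,s']$. So $\Div(F)$ is closed under $\max$, and its elements have the form $\frac1m([s]-[s'])$. A divisor is {\em integral} if one can take $m=1$, and {\em principal} if it is a rational multiple of some $[f]$, $f\in F^*$. By \cite[Theorem 1.2]{BDHS}, the formula $h(s)=\ell([s])$ identifies GVF structures on $F$ with linear maps $\ell:\Div(F)\to\Rr$ that are non-negative on non-negative functions and zero on principal divisors.

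\subsection{Hermitian spaces}
Let $\Cc_w$ be the completed algebraic closure at $w$. Give $\Cc_w^N$ the Euclidean norm if $w$ is archimedean, and the maximum norm otherwise. Put $h_2(y)=\int\log\|y\|_\omega\,d\nu$. Then $2m\,h_2(y)$ differs by $O(\log m)$ from the height of the tuple of all $y^{2\alpha}$ and $\binom m\alpha y^{2\alpha}$ with $|\alpha|=m$. So $h_2$ is a uniform limit of quantifier-free formulas. Conversely $h(y)=\lim\frac1mh_2(y_1^m,\ldots,y_N^m)$.

For a subspace $W\subset F^N$, let $h(W)$ and $h_2(W)$ be the heights of its Pl\"ucker vector. We have $h_2(W^\perp)=h_2(W)$, and Hadamard's inequality $h_2(W)\le\sum h_2(y_i)$ holds for every basis $(y_i)$ of $W$.

A {\em Hermitian space} over a field $F$ is a quotient $E=W/W'$ of subspaces $W'\subset W\subset F^N$. Each $E\otimes\Cc_w$ carries the subquotient norm. Every flag in $\Cc_w^N$ has an adapted orthonormal basis. It follows that subquotients, duals, direct sums and tensor products of Hermitian spaces are Hermitian spaces with the usual norms, and that the norm of a tensor product of linear maps is the product of the norms. If $F$ is a GVF, put
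\[ \deg E=h_2(W')-h_2(W),\qquad \mu(E)=\deg E/\dim E. \]
Thus $\deg E=-\int\log\|\eta\|_\omega\,d\nu$ for a generator $\eta$ of $\det E$. Degree is additive in exact sequences and changes sign under duality.

If $M$ is a GVF extension of $F$ and $\lambda:E\to M$ is a nonzero $F$-linear map, put $h_2(\lambda)=\int\log\|\lambda\|_\omega\,d\nu$, using the operator norm on $E\otimes\Cc_\omega$. The form $u\mapsto y\cdot u$ has height $h_2(y)$ on any quotient of $F^N$ through which it factors. An isomorphism $E\to F$ has height $\deg E$.

\begin{defn}\label{closed}
A subfield $F$ of a GVF $M$ is {\em $h$-closed} in $M$ if it is perfect and, for every $N$ and every nonzero $y\in M^N$,
\[ h_2(\spn yF)\le \dim\spn yF\cdot h_2(y). \]
\end{defn}

\begin{lem}\label{slope}
Let $F$ be $h$-closed in $M$, let $E\ne0$ be a Hermitian space over $F$, and let $\lambda:E\to M$ be $F$-linear and injective. Then $\mu(E)\le h_2(\lambda)$.
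\end{lem}

\begin{proof}
Write $E^*=W/W'$, and let $p$ be the Pl\"ucker vector of $W'$. The map $u\mapsto u\wedge p$ takes $E^*$ onto a subspace $W''$ of an exterior power of $F^N$, and multiplies norms by $\|p\|_w$. Hence
\[ h_2(\lambda\wedge p)=h_2(\lambda)+h_2(p),\qquad h_2(W'')=\dim E\cdot(\mu(E)+h_2(p)). \]
Injectivity of $\lambda$ means that $\spn{\lambda\wedge p}F=W''$. Now apply the definition.
\end{proof}

\section{The classical structures}\label{classical-s}

Let $K_0$ be one of the following.

(a) $\Qq^{alg}$ with the Weil height. Here $\kappa=1$.

(b) $k(t)^{alg}$ with $\hgt(t)=1$, where $k$ is any field, trivially valued. Here $\kappa=0$.

Both are existentially closed, by \cite[Theorem B]{Sz} and \cite[Theorem 2.1]{BH}. Let $T$ be the complete theory of $K_0$. Recall that $T$ is {\em stable} if there are no formula $\phi(x,y)$, number $\e>0$, and sequences $(a_i),(b_i)$ of bounded height in a model, such that $|\phi(a_i,b_j)-\phi(a_j,b_i)|\ge\e$ for all $i<j<\omega$. We refer to \cite{BU} for stability and forking in continuous logic.

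\begin{thm}\label{main}
$T$ is stable. Over any model $K$ of $T$, and for any $n\ge2$, there are exactly $|K|^{\aleph_0}$ complete $n$-types.
\end{thm}

The next statement takes the place of quantifier elimination.

\begin{thm}\label{types}
Let $M$ be a model of $T$.
\begin{enumerate}
\item A subfield of $M$ is definably closed if and only if it is $h$-closed in $M$.
\item For $B\subset M$, $\acl(B)$ is the field-theoretic algebraic closure of $\dcl(B)$.
\item Every height-preserving isomorphism between $h$-closed subfields of models of $T$ is elementary.
\end{enumerate}
\end{thm}

Already the case of one quantifier gives a purely arithmetic statement.

\begin{cor}
Let $Z$ be a constructible subset of $\mathbb A^l\times\mathbb A^m\times\mathbb A^n$ over $\Qq^{alg}$, and put
\[ \theta(a,b)=\inf\{h(1,z):(a,b,z)\in Z(\Qq^{alg})\}\in[0,\infty]. \]
If $(a_i)$ and $(b_j)$ are sequences of algebraic points of bounded height, then
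\[ \lim_i\lim_j\theta(a_i,b_j)=\lim_j\lim_i\theta(a_i,b_j) \]
whenever both sides exist.
\end{cor}

\begin{proof}
For each real $C$, $\min(\theta,C)$ is a formula. If the two limits differed, then for large $C$ suitable subsequences would contradict its stability.
\end{proof}

\begin{example}\label{ex}
(1) In an ultrapower of $K_0$ take $x,y_1,y_2$ algebraically independent over $K_0$, with $\hgt(y_i)=0$ and $\hgt(x)>\log3$. Put $x'=-(1+xy_1)/y_2$. The plane $W=\{u_0+xu_1+x'u_2=0\}$ has $h_2(W)>\log 3$. It contains $y=(1,y_1,y_2)$, and $h_2(y)\le\frac12\log3$. By Hadamard's inequality no other line in $W$ is this small. So $y$ is definable over $x,x'$, although it is transcendental over $K_0(x,x')$.

(2) Take a GVF structure on $K_0(x_1,x_2)$ with $\hgt(x_1)\ne\hgt(x_2)$. Average it with its image under the exchange of $x_1$ and $x_2$. Both structures embed into ultrapowers of $K_0$. They give $(x_1+x_2,x_1x_2)$ the same quantifier-free type and different complete types. So $T$ does not eliminate quantifiers.
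\end{example}

\section{Trees of flags}\label{tree-s}

Let $K$ be a GVF and $F$ a field extension of $K$. No heights on $F$ are needed in this section. Fix positive integers $r_1,\ldots,r_k$ with sum $N$. Divide the rows of a matrix $\Phi\in\GL_N(F)$ into consecutive blocks $\Phi_1,\ldots,\Phi_k$ of sizes $r_1,\ldots,r_k$, and put
\[ W_0=F^N,\qquad W_i=W_{i-1}\cap\ker\Phi_i,\qquad G_i(\Phi)=W_{i-1}/W_i. \]
Each $G_i(\Phi)$ is a Hermitian space. We use the linear isomorphism $\Phi_i:G_i(\Phi)\to F^{r_i}$ as a system of {\em coordinates} on it.

Let $A\subset F$ be a finite-dimensional $K$-subspace. A {\em tree of depth $n$ over $A$} assigns a matrix $\Phi^\sigma\in\GL_N(F)$ with entries in $A$ to each word $\sigma$ of length $<n$ in the letters $1,\ldots,k$. It determines Hermitian spaces with coordinates,
\[ G_\emptyset=F,\qquad G_{\sigma i}=G_\sigma\otimes G_i(\Phi^\sigma). \]
If $V$ is a Hermitian space over $K$, call a $K$-linear map $V\to G_\sigma$ {\em contracting} if $V\otimes_K\Cc_w\to G_\sigma\otimes_F\Cc_w$ has norm $\le1$ for every $w$. Given reals $c_1,\ldots,c_k$ and a word $\tau$, write $c(\tau)=\sum_jc_{\tau_j}$.

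\begin{prop}\label{tree}
Assume $\sum r_ic_i<0$. There is an $n$, depending only on $\dim A$, the $r_i$ and the $c_i$, with the following property. For every tree of depth $n$ over $A$ there are a word $\tau$ of length $n$, a Hermitian space $V\ne0$ over $K$, and an injective contracting map $V\to G_\tau$ whose image has coordinates in $A^n$, such that
\[ \mu(V)>c(\tau). \]
\end{prop}

\begin{proof}
We construct Hermitian spaces $V_\sigma$ over $K$, possibly zero, and injective contracting maps $V_\sigma\to G_\sigma$ with coordinates in $A^{|\sigma|}$. Start with $V_\emptyset=K\subset F$. Given $V_\sigma$, the map
\[ V_\sigma\otimes_KK^N\to G_\sigma\otimes_FF^N \]
is a direct sum of $N$ copies of the given one, so it is injective and contracting. Let $(W_i)$ be the flag of $\Phi^\sigma$, let $U_i$ be the preimage of $G_\sigma\otimes W_i$, and put $V_{\sigma i}=U_{i-1}/U_i$. The induced map $V_{\sigma i}\to G_{\sigma i}$ is injective. It is contracting, since passing to subspaces and quotients does not increase operator norms. Its coordinates are obtained by applying $\Phi^\sigma_i$, so they lie in $A^{|\sigma|+1}$.

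We have $\sum_i\dim V_{\sigma i}=N\dim V_\sigma$ and $\sum_i\deg V_{\sigma i}=N\deg V_\sigma$. Hence, with $\tau$ ranging over the words of length $n$,
\[ \sum_\tau\dim V_\tau=N^n,\qquad\sum_\tau\deg V_\tau=0. \]
Since $F$ is commutative, $\dim_KA^n\le(n+1)^{\dim A}$. So
\[ \dim V_\tau\le(n+1)^{\dim A}\prod_jr_{\tau_j}. \]
As $\sum r_ic_i<0$, we can fix $\theta>0$ with $\rho:=\frac1N\sum r_ie^{\theta c_i}<1$. Suppose $\deg V_\tau\le c(\tau)\dim V_\tau$ for every $\tau$. Then
\[ 1\le\sum_\tau\frac{\dim V_\tau}{N^n}(1+\theta c(\tau))\le\sum_\tau\frac{\dim V_\tau}{N^n}e^{\theta c(\tau)}\le(n+1)^{\dim A}\rho^n. \]
This is false for large $n$.
\end{proof}

\section{Quantifier-free types over an $h$-closed base}\label{qf-s}

Proposition \ref{tree} bounds a local rank in the sense of Shelah, and his counting argument applies.

\begin{prop}\label{qf}
Let $K$ be an infinite GVF, and $F=K(x)$ a finitely generated field extension. Let $S$ be the set of GVF structures on $F$ that extend the one on $K$, and in which $K$ is $h$-closed. Then $|S|\le|K|^{\aleph_0}$.
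\end{prop}

\begin{proof}
Let $A_m\subset F$ be the space of polynomials of degree $\le m$ in $x$. A {\em shape} is a triple $\delta=(m,N,c)$ with $c\in\Qq^N$ and $\sum c_i<0$. Fix a shape, and take all $r_i=1$. For $\Phi\in\GL_N(F)$ with entries in $A_m$, put
\[ S(\Phi,i)=\{\ell\in S:\deg_\ell G_i(\Phi)\le c_i\}. \]
For $Z\subset S$, let $\rk Z\ge0$ mean that $Z\neq\emptyset$. Let $\rk Z\ge n+1$ mean that for some such $\Phi$, $\rk(Z\cap S(\Phi,i))\ge n$ for all $i$.

We claim that $\rk S$ is finite. If $\rk S\ge n$, there is a tree of depth $n$ over $A_m$ such that for each word $\tau$ of length $n$, some $\ell_\tau\in S$ gives the line $G_\tau$ degree $\le c(\tau)$. Let $V\to G_\tau$ be injective and contracting, with $V\neq 0$. Compose it with an isomorphism $G_\tau\to F$, and apply Lemma \ref{slope} in $(F,\ell_\tau)$. This gives $\mu(V)\le c(\tau)$. So $n$ is bounded by Proposition \ref{tree}.

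For each $\ell\in S$ and each shape $\delta$, choose a finite intersection $Z_\delta(\ell)$ of sets $S(\Phi,i)$ that contains $\ell$ and has least possible rank. There are at most $|K|^{\aleph_0}$ possible families $(Z_\delta(\ell))_\delta$. We show that the family determines $\ell$.

Suppose $\ell\ne\ell'$ have the same family. They disagree on $h_2(s)$ for some tuple $s$, which we may take in some $A_m$. Complete $s$ to an invertible matrix $\Phi$ over $A_m$ with first row $s$; then $\deg G_1(\Phi)=h_2(s)$. The vectors $(\deg_\ell G_i(\Phi))_i$ and $(\deg_{\ell'}G_i(\Phi))_i$ are distinct, and both have sum $0$. So there are rationals
\[ c_i\ge\min(\deg_\ell G_i(\Phi),\deg_{\ell'}G_i(\Phi)) \]
with $\sum c_i<0$. For this shape put $Z=Z_\delta(\ell)=Z_\delta(\ell')$. Each $Z\cap S(\Phi,i)$ contains $\ell$ or $\ell'$, so by minimality it has the same rank as $Z$. Thus $\rk Z\ge\rk Z+1$, a contradiction.
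\end{proof}

\section{Composita}\label{comp-s}

Let $K$ and $L$ be subfields of a GVF $M$. Consider finite systems of conditions of the following forms, where $p,p_1,\ldots,p_N$ are polynomials over $L$ in the unknowns and $q,q'\in\Qq$:
\begin{itemize}
\item $p=0$, or $p\ne0$, or $p\in K$;
\item $q<h_2(p_1,\ldots,p_N)<q'$;
\item $p_1,\ldots,p_N$ are linearly independent over $K$.
\end{itemize}
Say that $L$ {\em reflects} $(M,K)$ if $L$ is perfect, and each such system with a solution in $M$ has a solution in $L$.

\begin{thm}\label{comp}
If $K$ is $h$-closed in $M$ and $L$ reflects $(M,K)$, then the compositum $KL$ is $h$-closed in $M$.
\end{thm}

\begin{proof}
The field $F=KL$ is perfect. Suppose $y\in M^N$ violates Definition \ref{closed} for $F$. So $E=\spn yF$ has dimension $r$ and $h_2(E)>r\,h_2(y)$. Choose $\Phi\in\GL_N(F)$ whose first $r$ rows form a basis of $E$. After clearing denominators, its entries lie in the $K$-span $A$ of a finite subset of $L$. Use blocks of sizes $r,1,\ldots,1$. Then $y=z\Phi_1$ for a row vector $z\in M^r$ whose entries are linearly independent over $F$. Also
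\[ \sum_{i\ge2}\deg G_i(\Phi)=\deg E^\perp=-h_2(E)<-r\,h_2(y). \]
So we can choose $c_i$ with $rc_1+\sum_{i\ge2}c_i<0$ and
\begin{equation}\label{strict}
h_2(z\Phi_1)<c_1,\qquad\deg G_i(\Phi)<c_i\quad(i\ge2).
\end{equation}
Let $n$ be given by Proposition \ref{tree}.

We now make $n$ copies of $(z,\Phi)$ inside $L$. Put $B_0=A^n$. For $j=1,\ldots,n$ we choose $z^j\in L^r$, and $\Phi^j\in\GL_N(L)$ with entries in $A$, satisfying \eqref{strict} and
\begin{equation}\label{indep}
\text{if } b_1,\ldots,b_r\in B_{j-1}\text{ and }\textstyle\sum_lz^j_lb_l=0,\text{ then all }b_l=0.
\end{equation}
We then put $B_j=B_{j-1}+\sum_lz^j_lB_{j-1}$. To see that the choice is possible, note that $B_{j-1}$ has a finite $K$-basis $\beta$ contained in $L$. Condition \eqref{indep} says that $z^j\otimes\beta$ is linearly independent over $K$. The pair $(z,\Phi)$ meets all the requirements in $M$, because $B_{j-1}\subset F$. They follow from finitely many conditions of the permitted forms that $(z,\Phi)$ satisfies; here the coefficients in $K$ of the entries of $\Phi$ are taken as further unknowns. So reflection provides $(z^j,\Phi^j)$.

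Form the tree with $\Phi^\sigma=\Phi^{|\sigma|+1}$, and let $V\to G_\tau$ be as in Proposition \ref{tree}. Define $\lambda_j:G_{\tau_j}(\Phi^j)\to M$ to be $z^j\Phi^j_1$ if $\tau_j=1$, and $\Phi^j_{\tau_j}$ otherwise. By \eqref{strict}, $h_2(\lambda_j)<c_{\tau_j}$. Take a nonzero tensor in $G_\tau$ with coordinates in $B_0$, and apply $\lambda_1,\ldots,\lambda_n$ to its factors in turn. By \eqref{indep}, after $j$ steps we have a nonzero tensor with coordinates in $B_j$. Hence the composite of $V\to G_\tau$ with $\lambda_1\otimes\cdots\otimes\lambda_n$ is an injective map $V\to M$, of height less than $c(\tau)$. Lemma \ref{slope} gives $\mu(V)<c(\tau)$, a contradiction.
\end{proof}

\begin{cor}\label{countable}
Let $K$ be $h$-closed in a perfect GVF $M$. Every countable subset of $M$ lies in a countable subfield $L$ such that $KL$ is $h$-closed in $M$.
\end{cor}

\begin{proof}
There are countably many systems over a countable field. Adjoin a solution of each solvable one, take the perfect closure, and repeat $\omega$ times.
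\end{proof}

\section{Amalgamation}\label{amalg-s}

\begin{thm}\label{amalg}
Let the GVF $F$ be $h$-closed in each of two GVF extensions $L_1,L_2$. Let $L=L_1L_2$ be any compositum in which $L_1$ and $L_2$ are algebraically independent over $F$. Then $L$ has a GVF structure extending those of $L_1$ and $L_2$.
\end{thm}

\begin{proof}
Given finite tuples $x_i$ in $L_i$, choose a countable perfect $F'\subset F$ over which the ideals of $x_1$ and of $x_2$ over $F$ are defined. Then $F'(x_i)$ is linearly disjoint from $F$ over $F'$, so the hypotheses hold for $F',F'(x_1),F'(x_2)$. The height of a tuple of $L$ is bounded a priori in terms of heights in $L_1$ and $L_2$. By compactness we may therefore assume that $F$ is countable and that the $L_i$ are finitely generated over it.

Let $\ell_i$ be the functional of $L_i$. Let $H\subset\Div(L)$ be spanned by $\Div(L_1)$, $\Div(L_2)$ and the principal divisors. Every divisor is bounded above by an element of $H$. Indeed $-[s']$ is bounded above by a principal divisor. And after clearing denominators, the entries of a tuple $s$ are sums of at most $2^k$ entries of $a\otimes b$, for some tuples $a$ in $L_1$ and $b$ in $L_2$; then $[s]\le[a]+[b]+k[1,2]$.

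\medskip\noindent{\bf Claim.} If $D_i\in\Div(L_i)$ are integral, $f\in L^*$, and $[f]\le D_1+D_2$, then $\ell_1(D_1)+\ell_2(D_2)\ge0$.
\medskip

The Claim shows that $\ell_1$, $\ell_2$ and the zero map on principal divisors combine to a well-defined positive functional on $H$. By M.~Riesz's extension theorem it extends to a positive functional on $\Div(L)$, as required.

To prove the Claim write $D_2=[y]-[y']$, where all entries of $y'$ are nonzero. Choose a normal projective model $Y$ of $L_2/F$ on which $y$ generates an invertible sheaf $\mathcal L$ of rational functions. We may replace $y,y'$ by $y\otimes e,y'\otimes e$, where $e$ is a basis of the sections of a sufficiently ample sheaf. So we may assume that for all $m\ge1$ the space $R_m=H^0(Y,\mathcal L^m)\subset L_2$ is spanned over $F$ by the monomials of degree $m$ in $y$. This presents $R_m$ as a quotient of a standard space, hence as a Hermitian space. Put
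\[ E_m=\{u\in L_2:u\,y_l'^{\,m}\in R_m\text{ for all }l\}, \]
a Hermitian space through the embedding $u\mapsto(u\,y_l'^{\,m})_l$ into $\bigoplus_lR_m$. At an absolute value $w$ of $L_2$, the inclusion $R_m\to L_2$ has norm $\|(y^\alpha)_{|\alpha|=m}\|_w$. So the inclusion $\iota_m:E_m\to L_2$ has norm at most this quantity divided by $\max_l|y'_l|_w^m$, and
\begin{equation}\label{am1}
h_2(\iota_m)\le m\,\ell_2(D_2)+O(\log m).
\end{equation}

Since $F$ is perfect, $Y_{L_1}$ is normal. It is thus the disjoint union of its irreducible components, and $L$ is the function field of one of them, $Z$. Extend $f$ by zero on the others. The hypothesis says that
\begin{equation}\label{am2}
|fy'_l|_w\le e^{D_1(w)}\max_i|y_i|_w
\end{equation}
for every absolute value $w$ of $L$. Taking for $w$ the divisorial valuations of $Z$, we see that $g_l=fy'_l$ is a global section of $\mathcal L$ on $Y_{L_1}$. That is, $g_l\in R_1\otimes_FL_1$. Hence $f^m$ is a nonzero element of $E_m\otimes_FL_1$, with image $(g_l^m)_l$.

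Fix an absolute value $v$ of $L_1$. The graded ring $\Cc_v\oplus\bigoplus_{m\geq1}R_m\otimes\Cc_v$ is a quotient of a polynomial ring. Give it the quotient $\|\cdot\|'$ of the $\ell^1$ norm on coefficients if $v$ is archimedean, and of the maximum norm otherwise. This norm is submultiplicative and dominates the Hermitian norm on each graded piece. By the spectral radius formula \cite[Theorem 1.3.1]{Be}, $\lim_m(\|g_l^m\|')^{1/m}$ is the largest value of $g_l$ under a bounded multiplicative seminorm. It is therefore at most the supremum of $|g_l|/\max_i|y_i|$ on the analytic space of $Z$ over $\Cc_v$. The points lying over the generic point of $Z$ are dense in that space. So by \eqref{am2} the limit is at most $e^{D_1(v)}$. Thus in $E_m\otimes\Cc_v$ we have
\[ \limsup_m\tfrac1m\log\|f^m\|_v\le D_1(v). \]
Writing each $g_l$ as a linear form in $y$ over $L_1$, we see that the functions $\frac1m\log\|f^m\|_v$ have a common integrable upper bound. By Fatou's lemma,
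\begin{equation}\label{am3}
\int\log\|f^m\|_v\,d\nu(v)\le m\,\ell_1(D_1)+o(m).
\end{equation}

Let $G\subset E_m$ be the smallest $F$-subspace with $f^m\in G\otimes L_1$. Then $f^m$ is an injective map $G^*\to L_1$, and $\iota_m$ restricts to an injective map $G\to L_2$. By Lemma \ref{slope}, \eqref{am3} and \eqref{am1},
\[ -\mu(G)\le m\,\ell_1(D_1)+o(m),\qquad\mu(G)\le m\,\ell_2(D_2)+o(m). \]
Add these, divide by $m$, and let $m\to\infty$.
\end{proof}

\section{Volume over a model}\label{vol-s}

\begin{prop}\label{ec}
Every model of $T$ is existentially closed. Hence, by Robinson's test, every embedding between models of $T$ is elementary.
\end{prop}

As in \cite{BH} and \cite{Sz}, we maximize the ratio of a volume to a power of the given functional. Volume is defined through filtered linear series, as in \cite{BC}. Lemma \ref{fujita} is a form of Fujita approximation; compare \cite{Li}. Castelnuovo's pencil trick replaces the differentiability theorem. Note that models of $T$ are algebraically closed and have elements of positive height.

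\begin{lem}[Absolute Siegel lemma]\label{siegel}
If $K\models T$, every subspace $W\subset K^N$ of dimension $r\geq 1$ has a basis $(x_i)$ with $\sum h(x_i)\le h(W)+\kappa r\log r+1$.
\end{lem}

\begin{proof}
First let $K=K_0$, with any $\e>0$ in place of $1$. For $k(t)^{alg}$ this is \cite[Theorem 2.2]{RT}. Over $\Qq^{alg}$, Zhang's theorem on successive minima gives any Hermitian adelic bundle of rank $r$ and degree $\delta$ a basis whose heights have sum at most $-\delta+\frac r2\log r+\e$ (\cite[Theorem 5.2]{Zh}, \cite[\S3]{GR}). At each place choose a largest Pl\"ucker coordinate of $W$, and declare the $r$ corresponding coordinate functions orthonormal. Then $\delta=-h(W)$. By Cramer's rule, the maximum norm on $W$ is at most $\sqrt r$ times this norm at archimedean places, and equals it elsewhere. This proves the statement for $K_0$.

The $x_i$ can be scaled to have a coordinate $1$, and their coordinates then have height bounded in terms of $h(W)$ and $r$. So the statement passes to models of $T$.
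\end{proof}

\subsection{Sections}
Let $K$ be a countable model of $T$, and $F=K(X)$ a function field of dimension $d\ge1$. Let $\ell$ be a GVF structure on $F$ extending that of $K$, given by $(\Omega,\nu)$. Let $\Omega_K\subset\Omega$ consist of the absolute values that are nontrivial on $K$.

For $D\in\Div(F)$, let $H^0(D)$ consist of $0$ and of those $g\in F^*$ with $[g]\le D$ at every absolute value trivial on $K$. For a nontrivial absolute value $v$ of $K$, put
\[ \|g\|_{D,v}=\sup_{w|v}|g|_we^{-D(w)}. \]
On a suitable normal projective model, $D$ is a $\Qq$-combination of pullbacks of $\mathcal O(1)$ with the Weil metrics, and these are its global sections with their supremum norms. As $K$ is algebraically closed, the $K$-points of any dense open subset $X^\circ$ are dense in the analytic space. So for small enough $X^\circ$,
\begin{equation}\label{points}
\|g\|_{D,v}=\sup_{p\in X^\circ(K)}|g(p)|_ve^{-D_p(v)},
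\end{equation}
where $D_p\in\Div(K)$ is obtained by evaluating at $p$ the tuples that define $D$.

For a subspace $V\subset H^0(D)$ with basis $e_1,\ldots,e_r$, put
\[ \adeg V=-\int_{\Omega_K}\log\|e_1\wedge\cdots\wedge e_r\|\,d\nu. \]
Here the norm of an element of $\det V$ is the infimum of $\prod\|x_i\|$ over its expressions as $x_1\wedge\cdots\wedge x_r$ over the completion. The integral is finite \cite[\S6.1]{CM1}. Write $\adeg g$ for $\adeg Kg$. The product formula in $F$ gives
\begin{equation}\label{liou}
\adeg g\le\ell(D).
\end{equation}

\begin{lem}\label{basis}
Let $D$ be integral, and let $V\subset H^0(D)$ have dimension $r\geq 1$. Every basis $(g_i)$ of $V$ satisfies $\sum\adeg g_i\le\adeg V$. Some basis satisfies $\sum\adeg g_i\ge\adeg V-3\kappa r\log r-2$.
\end{lem}

\begin{proof}
The first statement is immediate. Let $Z\subset X^\circ(K)$ be a finite set on which no nonzero element of $V$ vanishes identically. Let $\|g\|_Z$ be the maximum over $p\in Z$ in \eqref{points}, and put
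\[ \Delta_Z=\max_{p_1,\ldots,p_r\in Z}|\det e_i(p_j)|\prod_je^{-D_{p_j}},\qquad\Delta=\sup_Z\Delta_Z. \]
Let $\rho$ be $r$ at archimedean places and $1$ elsewhere. Then $\Delta\le\rho^r\|e_1\wedge\cdots\wedge e_r\|$. By Cramer's rule, $\|g\|\le\rho\,(\Delta/\Delta_Z)\|g\|_Z$ for all $g\in V$. Since $X^\circ(K)$ is countable, monotone convergence lets us choose $Z$ with $r\int\log(\Delta/\Delta_Z)\le1$.

Write $-D_p=[a_p]-[b]$ for $p\in Z$, with a common tuple $b$. Map $V$ onto a subspace $W\subset K^N$ by $g\mapsto x(g)=(g(p)a_p)_{p\in Z}$. Then
\[ \int\log\|g\|_Z=h(x(g))-h(b),\qquad\int\log\Delta_Z=h(W)-r\,h(b). \]
Lemma \ref{siegel} gives a basis with $\sum_i\int\log\|g_i\|_Z\le\int\log\Delta_Z+\kappa r\log r+1$. Combine this with the inequalities of the previous paragraph.
\end{proof}

\subsection{Volume}
Let $\hat h^0(D)$ be the supremum of $\sum\adeg g_i$ over all linearly independent families in $H^0(D)$, the empty one included. For $m\geq1$ let $R^t_m$ be spanned by the $g\in H^0(mD)$ with $\adeg g>mt$. Choosing a family adapted to this filtration shows that
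\[ \hat h^0(mD)=m\int_0^\infty\dim R^t_m\,dt. \]
Each $R^t=K\oplus\bigoplus R^t_m$ is a graded subalgebra of a section ring. For such an algebra $R$, the limit $\vol R=\lim d!\dim R_m/m^d$ along $m=j!$ exists, and is the supremum of the volumes of the finitely generated graded subalgebras (\cite{KK}; see also \cite[\S\S5, 8]{BH}). By \eqref{liou}, $R^t_m=0$ for $t\geq\ell(D)$. So by dominated convergence, along the same $m$,
\[ \avol(D):=\lim\frac{(d+1)!\,\hat h^0(mD)}{m^{d+1}}=(d+1)\int_0^\infty\vol R^t\,dt. \]
This function is monotone, and homogeneous of degree $d+1$.

\begin{lem}\label{pencil}
Let $f\in F^*$ and $P=[1,f]$. For every $D$, the function $t\mapsto\avol(D+tP)$ is convex on $\Qq$.
\end{lem}

\begin{proof}
Let $D$ be integral and let $V\subset H^0(D)$ have dimension $r\geq 1$. Put
\[ V^-=V\cap f^{-1}V\subset H^0(D-P),\qquad V^+=V+fV\subset H^0(D+P). \]
The maps $g\mapsto(fg,-g)$ and $(a,b)\mapsto a+fb$ form an exact sequence
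\[ 0\to V^-\to V\oplus V\to V^+\to0. \]
With the maximum of the two norms in the middle, the first map is isometric. The second has norm $\le2$ at archimedean places and $\le1$ elsewhere. Determinant norms are multiplicative in exact sequences of ultrametric or Hermitian normed spaces \cite[Chapter 1]{CM1}. By John's theorem the same holds for all archimedean norms, up to a factor $(2r)^{O(r)}$. Hence
\[ \adeg V^-+\adeg V^+\ge2\adeg V-O(r\log2r), \]
with an absolute implied constant. By Lemma \ref{basis},
\[ \hat h^0(D-P)+\hat h^0(D+P)\ge2\hat h^0(D)-O(r\log2r), \]
where now $r=\dim H^0(D)$. Apply this to $mD$ and $f^{mt}$, with $t>0$ and $m$ sufficiently divisible. Then $r=O(m^d)$, so $\avol(D-tP)+\avol(D+tP)\ge2\avol(D)$ for every $D\in\Div(F)$. On $\Qq$, midpoint convexity implies convexity.
\end{proof}

Call a divisor {\em free} if it has the form
\[ A=\max_j\tfrac1{m_j}([g_j]+C_j), \]
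with finitely many $g_j\in F^*$, positive integers $m_j$, and $C_j\in\Div(K)$ with $\ell(C_j)>0$. Replacing the $g_j$ by powers, we may assume that all $m_j$ equal $m$ and that $C_j=[a_j]-[b]$. Then $mA=[s]-[b]$, with $s=(g_ja_j)_j$. Positive rational multiples of $A$ are free, and so is $A+t[1,f]$ for rational $t\ge0$.

\begin{lem}\label{fujita}
If $\avol(D)>\e>0$, there is a free $A$ with $\avol(A)\ge\avol(D)-\e$ and $\ell(A)\le\ell(D)+\e$.
\end{lem}

\begin{proof}
The function $t\mapsto\vol R^t$ is non-increasing. Choose $0=t_0<t_1<\cdots<t_k$ and finitely generated subalgebras $S_i\subset R^{t_i}$ such that
\[ (d+1)\sum_{i\geq 1}(t_i-t_{i-1})\vol S_i\ge\avol(D)-\e. \]
We may assume $S_i$ is generated by elements $g\in H^0(m_gD)$ with $\adeg g>m_gt_i$. By \eqref{points}, $\log\|g\|$ is an increasing limit on $\Omega_K$ of elements of $\Div(K)$. Choose such an element $C_g\le\log\|g\|$, close to it in $L^1$. Let $A=\max_g\frac1{m_g}([g]-C_g)$, the maximum being over all these generators.

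As $-\ell(C_g)\ge\adeg g>0$, the divisor $A$ is free. Each $g$ lies in $H^0(m_gA)$, with norm at most $e^{C_g}$, so its degree there is at least its degree for $m_gD$. Thus $S_i$ is contained in the algebra $R^{t_i}$ of $A$, which gives the bound on $\avol(A)$. Finally $A\le D$ outside $\Omega_K$, and $A\le D+\sum_g(\log\|g\|-C_g)$ on $\Omega_K$. Integration gives the bound on $\ell(A)$.
\end{proof}

\subsection{Intersection numbers}
We quote four facts. Write $\deg A$ for the top self-intersection of the $\Qq$-line bundle underlying $A$.
\begin{enumerate}
\item[(I1)] There is a symmetric multilinear product $D_0\cdots D_d$ on $\Div(F)$, which vanishes if one argument is principal. For $C\in\Div(K)$ we have $A^d\cdot C=\ell(C)\deg A$. See \cite{CM2} and \cite[\S3]{DHS}.
\item[(I2)] Let $A=[s]-[b]$, where $b$ is a tuple in $K$ and $s$ defines a generically finite map to projective space. Then
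\[ \adeg H^0(mA)=A^{d+1}\frac{m^{d+1}}{(d+1)!}+o(m^{d+1}). \]
This is the Hilbert--Samuel theorem of \cite{CM3} for ample line bundles with semipositive metrics, applied on the normalization in $F$ of the image of $s$.
\item[(I3)] In a flat projective family, intersection numbers of pullbacks of $\mathcal O(1)$ with the Weil metrics depend continuously on the quantifier-free GVF type of the parameter \cite[Theorem 1.4]{DHS}.
\item[(I4)] Over $K_0$, a free divisor $A$ is nef, since its metrics are semipositive and it gives every point positive height. Hence $A^d\cdot D\ge0$ whenever $D\ge0$. For number fields see \cite[\S2]{Mo}. For function fields this is the usual positivity of nef against effective divisors, on a model over a curve.
\end{enumerate}

\begin{lem}\label{hs}
If $A$ is free and $\avol(A)>0$, then $\avol(A)=A^{d+1}$.
\end{lem}

\begin{proof}
By homogeneity assume $A=[s]-[b]$, with $s=(g_ja_j)_j$ as above. As the volume is positive, $s$ is generically finite. The ring $\bigoplus H^0(mA)$ is a finite module over the subalgebra generated by the $g_j\in H^0(A)$, and $\adeg g_j>0$. So for some constant $c\geq0$, each $H^0(mA)$ is spanned by elements of degree $\ge-c$. Any independent family can therefore be completed to a basis at a cost of $O(m^d)$ in the sum of degrees. By Lemma \ref{basis}, $\hat h^0(mA)=\adeg H^0(mA)+O(m^d\log m)$. Now use (I2).
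\end{proof}

\begin{proof}[Proof of Proposition \ref{ec}]
Every model of $T$ is an elementary submodel of an ultrapower $K^*=K_0^U$, so it suffices to treat $K^*$. Take a finite system over a countable $K\prec K^*$, with a solution $a$ in some extension of $K^*$.

Let $s=(s_0,\ldots,s_N)$ have nonzero entries, and let $\alpha_1,\ldots,\alpha_N$ be the roots of $\sum s_j^mx^j$. By Gauss's lemma and the standard bounds for the Mahler measure,
\[ \Bigl|m\,h(s)-\sum\hgt(\alpha_i)\Bigr|\le\kappa N\log2. \]
Adjoin such roots to $K(a)$, for one large $m$ and for each tuple whose height occurs in the system. This gives a GVF $(F,\ell)$, finitely generated over $K$. It now suffices to show the following. If $X^\circ$ is an affine model of $F$ and $f_1,\ldots,f_k$ are nonzero regular functions on it, then there are points $p\in X^\circ(K^*)$ with every $\hgt f_j(p)$ arbitrarily close to $\hgt f_j$. We may assume that the $f_j$ generate the coordinate ring and that $d=\dim X^\circ\geq1$.

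Fix a normal projective model $X\subset\mathbb P^N$. Giving the valuation of each prime divisor $Z$ of $X$ the mass $\deg Z$ defines a GVF structure $\gamma$ on $F$, trivial on $K$. A nonzero element of $H^0(mD)$ determines an effective divisor on $X$ of degree $m\gamma(D)$. Its multiplicity at a smooth point is at most this degree. So $\dim H^0(mD)\le\binom{m\gamma(D)+d}d$ when $mD$ is integral and $H^0(mD)\neq0$. With \eqref{liou}, this shows that if $\avol(D)>0$, then $\ell(D)$ and $\gamma(D)$ are positive and
\[ \avol(D)\le(d+1)\,\ell(D)\,\gamma(D)^d. \]
We may replace $\ell$ by $\ell+\e\gamma$ for a small $\e>0$. This changes neither $\Omega_K$ nor $\avol$, and afterwards
\[ \beta=\sup\{\avol(D)/\ell(D)^{d+1}:\avol(D)>0\} \]
is finite. Divisors of positive volume exist: take $[1,x_1,\ldots,x_d]+[1,c]$, with $x$ a transcendence basis and $c\in K$ of positive height.

By Lemma \ref{fujita} there are free $A_n$ with $\ell(A_n)\to1$ and $\avol(A_n)\to\beta>0$. Let $P=[1,f]$. By Lemma \ref{hs}, $\avol(A_n+tP)=(A_n+tP)^{d+1}$ for rational $t\ge0$. By Lemma \ref{pencil}, the graph of $t\mapsto\avol(A_n+tP)$ lies above its right tangent at $0$. So for small rational $t$ of either sign,
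\[ \avol(A_n)+(d+1)\,t\,A_n^d\cdot P\le\avol(A_n+tP)\le\beta\,(\ell(A_n)+t\hgt f)^{d+1}. \]
Let $n\to\infty$, and then let $t\to0$ from each side. We find $A_n^d\cdot P\to\beta\hgt f$. For $f=c$ this gives $\deg A_n\to\beta$, by (I1). So we can fix a free $A$ such that each $A^d\cdot[1,f_j]/\deg A$ is as close as we wish to $\hgt f_j$.

Spread the data $X^\circ,A,f_j$ out to a flat family over a finitely generated $K_0$-subalgebra of $K^*$. They are then the ultraproduct of fibres $X_i^\circ,A_{(i)},f_{j,i}$ over $K_0$. For almost all $i$, $X_i^\circ$ is a variety, $A_{(i)}$ is free, and $\deg A_{(i)}=\deg A$. By (I3),
\[ \lim_UA_{(i)}^d\cdot[1,f_{j,i}]=A^d\cdot[1,f_j]. \]
By (I1) and (I4), $D\mapsto A_{(i)}^d\cdot D/\deg A$ is a GVF structure on $K_0(X^\circ_i)$ extending that of $K_0$. (If $k$ is uncountable, replace it here by a countable subfield.) Since $K_0$ is existentially closed, there are $p_i\in X_i^\circ(K_0)$ with each $\hgt f_{j,i}(p_i)$ as close as we wish to $A_{(i)}^d\cdot[1,f_{j,i}]/\deg A$. The $p_i$ have bounded height on a set in $U$, and $p=(p_i)$ is the required point.
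\end{proof}

\section{Stability of $\Qq^{alg}$ and $k(t)^{alg}$}\label{stab-s}

Let $\Mm$ be a sufficiently saturated and homogeneous model of $T$. All other models are taken to be small.

\begin{proof}[Proof of Theorem \ref{types}]
(3) Let $F$ be $h$-closed in models $M_1$ and $M_2$. By Theorem \ref{amalg} they embed over $F$ into a common GVF. Since $M_1$ is existentially closed, this GVF embeds into an ultrapower of $M_1$. Both resulting embeddings of the $M_i$ are elementary, by Proposition \ref{ec}. So $F$ has the same type in $M_1$ and in $M_2$.

(1) We may assume $M\prec\Mm$. Let $F\subset M$ be definably closed. Then $F$ is a perfect field. Given $y\in M^N$, the span $W$ of its conjugates under $\operatorname{Aut}(\Mm/F)$ is invariant, so its reduced echelon basis lies in $F^N$. It follows that $W=\spn yF\otimes\Mm$. Apply Hadamard's inequality to a basis of $W$ consisting of conjugates of $y$. This gives the inequality of Definition \ref{closed}.

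Conversely let $F$ be $h$-closed in $M$, and let $a\in M\smallsetminus F$. Since $F$ is perfect, the ring $M\otimes_FM$ is reduced. So some minimal prime does not contain $a\otimes1-1\otimes a$. Its residue field is a compositum of two copies of $M$ that are algebraically independent over $F$. Give it a GVF structure by Theorem \ref{amalg}, and embed it into $\Mm$ over the first copy. The second copy gives an elementary embedding $\sigma:M\to\Mm$ over $F$ with $\sigma(a)\ne a$. So $a\notin\dcl(F)$.

(2) Apply the last argument to $F=\dcl(B)$. If $a$ is transcendental over $F$, then $\sigma(a)\notin M$. All conjugates of an element of $\acl(F)$ lie in $M$, so $a\notin\acl(F)$. The other inclusion is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K\models T$, and let $M\succ K$ realize all $n$-types over $K$. By Theorem \ref{types}(1), $K$ is $h$-closed in $M$. For $a\in M^n$, Corollary \ref{countable} gives a sequence $b=(b_i)_{i<\omega}$ beginning with $a$, such that $K(b)$ is $h$-closed in $M$. By Theorem \ref{types}(3), the quantifier-free type of $b$ over $K$ determines the complete type of $a$ over $K$.

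This quantifier-free type is given by specifying, for each $m$, a prime ideal of $K[x_0,\ldots,x_m]$ and a GVF structure on its residue field in which $K$ is $h$-closed. There are at most $|K|$ ideals, and by Proposition \ref{qf} at most $|K|^{\aleph_0}$ structures for each. So there are at most $|K|^{\aleph_0}$ complete $n$-types over $K$. This bound, for all $K$ and $n$, is equivalent to stability \cite[\S8]{BU}.

For the lower bound, fix a GVF structure $\ell_0$ on the rational function field $K(x_1,x_2)$ extending that of $K$; any two algebraically independent elements of $\Mm$ provide one. For $c\in K$, let $\gamma_c$ be the standard structure of $K(x_1,x_2)$ as a rational function field over the trivially valued field $K(x_1+cx_2)$. It gives $x_1+c'x_2$ height $0$ if $c'=c$, and height $1$ otherwise. So the structures
\[ \ell_0+\sum_{i\ge1}2^{-i}\gamma_{c_i}, \]
where $(c_i)$ runs over the injective sequences in $K$, are pairwise distinct. There are $|K|^{\aleph_0}$ of them, and each is realized in $\Mm$ by Proposition \ref{ec}.
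\end{proof}

\section{Independence}

Since $T$ is stable, it has a canonical notion of independence. For models, it is independence at the quantifier-free level together with the inequality of Definition \ref{closed}. Finite satisfiability is meant in the usual approximate sense; equations and inequations are satisfied exactly.

\begin{thm}
Let $K\prec L_1,L_2\prec\Mm$. Then $L_1$ and $L_2$ are independent over $K$ if and only if
\begin{enumerate}
\item the quantifier-free type of $L_2$ over $L_1$ is finitely satisfiable in $K$, and
\item the compositum $L_1L_2$ is $h$-closed in $\Mm$.
\end{enumerate}
In particular, the definable closure of two independent models is the field they generate.
\end{thm}

\begin{proof}
We first check that $L_1$ reflects $(L_1^U,K^U)$, for any ultrafilter $U$. A solution of a system in $L_1^U$ is represented by a sequence of tuples in $L_1$, and we claim that almost all of these tuples are solutions. Only linear independence needs an argument. Let $y=(y_i)$ have entries independent over $K^U$, and suppose that almost every $y_i$ has entries dependent over $K$. Since $K$ is $h$-closed in $L_1$, the proper subspaces $\spn{y_i}K$ have bounded height. Each lies in a hyperplane whose nonzero coefficients are, up to sign, among its Pl\"ucker coordinates. These hyperplanes have bounded height, so they give a relation on $y$ over $K^U$, a contradiction. Finally, elements of $L_1$ that are independent over $K$ remain so over $K^U$. This proves the claim. As $K^U\prec L_1^U$, Theorems \ref{comp} and \ref{types} show that $K^UL_1$ is definably closed.

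Suppose $L_1,L_2$ are independent over $K$. The complete type of $L_2$ over $L_1$ is then finitely satisfiable in $K$, which gives (1). It also lets us assume that $L_2\subset K^U\subset L_1^U\prec\Mm$ for some $U$. Let $z\in\dcl(L_1L_2)$. Then $z\in K^UL_1$, so
\[ z\,q(u)=p(u),\qquad q(u)\ne0, \]
for a tuple $u$ in $K^U$ and polynomials $p,q$ over $L_1$. The type of $K^U$ over $L_1$ is finitely satisfiable in $K$, so $K^U$ is independent from $L_1$ over $K$. Hence $u$ is independent from $\dcl(L_1L_2)$ over $L_2$. As $L_2$ is a model, the displayed conditions have a solution in $L_2$. So $z\in L_1L_2$, and (2) follows from Theorem \ref{types}(1).

Conversely assume (1) and (2). Let $L_2'$ realize the type of $L_2$ over $K$, independently from $L_1$. For a stable formula $\phi$, a $\phi$-type over $L_1$ that is finitely satisfiable in $K$ is determined by its restriction to $K$. So $L_2$ and $L_2'$ have the same quantifier-free type over $L_1$. Both composita are $h$-closed, so by Theorem \ref{types}(3) the complete types agree.
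\end{proof}

\begin{question}
What are the canonical bases of types in $T$, and which imaginary sorts are needed to contain them? Does a form of Zilber's trichotomy hold?
\end{question}

\end{document}
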